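# The relaxed area of planar graphs in any codimension, and De Giorgi's envelope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the domain and the value of the $L^1$-relaxed area of graphs for all maps from a planar Lipschitz domain into $\mathbb R^N$. The relaxed area is the least Dirichlet energy of a parametrization whose horizontal part is a monotone map. We deduce that minimizers of the relaxed area are analytic, and we compute it for separated point singularities without symmetry assumptions. In every dimension we prove a formula for De Giorgi's subadditive envelope. Finally, we show that subadditivity fails even for a homeomorphism.

## 1. Introduction

For a bounded open set $U\subset\mathbb R^n$ and maps into $\mathbb R^N$, put
$$\mathcal A(w,U)=\int_U|M(\nabla w)|\,dx,\qquad \overline{\mathcal A}(u,U)=\inf\Big\{\liminf_k\mathcal A(u_k,U):u_k\in C^1(U),\ u_k\to u\text{ in }L^1(U)\Big\}.$$
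Here $M$ is the vector of all minors, including the minor $1$ of order zero. For $BV$ maps, $\nabla$ is the approximate gradient. Throughout, $\Omega$ is a bounded connected Lipschitz open set.

### Previous results

For $N=1$, the domain of $\overline{\mathcal A}$ is $BV$ and there is a classical integral formula. For $n,N\ge2$, Acerbi and Dal Maso [AD] proved that $\overline{\mathcal A}$ extends $\mathcal A$. They also confirmed De Giorgi's conjecture [DG] that $\overline{\mathcal A}(u,\cdot)$ need not be subadditive. Thus no integral formula exists.

Finding the domain and the value of $\overline{\mathcal A}$ is the basic problem of the subject. It is described as far from solved in [BES1], and as out of reach even for $n=N=2$ in [BSS]. The recent paper [MS] lists two nontrivial planar examples with known value:

* the symmetric triple junction on a disc, by Bellettini–Paolini [BP] and Scala [S1];
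* the vortex $x/|x|$ on a disc, by Bellettini–Elshorbagy–Scala [BES1, BES2], and for large discs by [AD].

In both cases the value is given by a Plateau problem, and the lower bounds in [S1, BES2] use symmetrization. Without symmetry there are upper bounds [BEPS, BSS]. Cartesian currents give a lower bound, but it is not sharp, as the "double eight" map shows [S2, MS].

De Giorgi also introduced the envelope
$$\lambda_u(E)=\inf\Big\{\sum_i\overline{\mathcal A}(u,A_i):A_i\subset\Omega\text{ open},\ E\subset\bigcup_{i=1}^\infty A_i\Big\}.$$
His Conjecture 3, in the planar form considered in [BSS], is the identity
$$\lambda_u(\Omega)=\inf\{\overline{\mathcal A}(u,\Omega\setminus C):C\text{ finite}\}.\tag{1.1}$$
It was proved in [BSS] for $u\in W^{1,1}(\Omega;\mathbb S^1)$.

### New results

Let $n=2$, let $\mathbb D$ be the unit disc, and fix an open disc $B\supset\overline\Omega$. Let $\mathcal M$ be the set of continuous surjections $\phi:\overline{\mathbb D}\to\overline B$ of class $W^{1,2}$ that are *monotone*, meaning that every fibre $\phi^{-1}(x)$ is connected. Write $J\phi=\det\nabla\phi$.

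**Definition.** A *monotone parametrization* of $u\in L^1(\Omega;\mathbb R^N)$ is a pair $X=(\phi,v)$, with $\phi\in\mathcal M$ and $v\in W^{1,2}_{\rm loc}(\Sigma;\mathbb R^N)$ on $\Sigma=\phi^{-1}(\Omega)$, such that
$$v=u\circ\phi\quad\text{a.e. on }\Sigma\setminus Z,\qquad Z=\{z\in\Sigma:J\phi(z)=0\}.$$
We denote the set of these pairs by $\mathcal P(u)$, and put
$$\operatorname{Area}(X)=\int_\Sigma|\partial_1X\wedge\partial_2X|,\qquad E(X)=\frac12\int_\Sigma|\nabla X|^2 .$$

The map $v$ is unconstrained on $Z$. A region that $\phi$ collapses to a point carries a vertical disc. A region collapsed to a curve carries a wall over a jump, or a tube such as the catenoid of [BES1].

**Theorem 1 (domain and value).** Let $n=2$, $N\ge1$ and $u\in L^1(\Omega;\mathbb R^N)$. Then
$$\overline{\mathcal A}(u,\Omega)=\inf_{X\in\mathcal P(u)}\operatorname{Area}(X)=\inf_{X\in\mathcal P(u)}E(X).$$
In particular, $u$ has finite relaxed area if and only if it has a monotone parametrization of finite energy. In that case both infima are attained by a weakly conformal $X$, and
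$$\overline{\mathcal A}(u,\Omega)=\mathcal A(u,\Omega)+\min_{X\in\mathcal P(u)}\int_Z|\partial_1X\wedge\partial_2X|.\tag{1.2}$$

The main motivation for relaxing the area is the Cartesian Plateau problem in higher codimension. Theorem 1 gives interior regularity for that problem.

**Theorem 2 (regularity).** Let $n=2$, let $V\subset\Omega$ be open, and let $\overline{\mathcal A}(u,\Omega)<\infty$. Suppose that $\overline{\mathcal A}(u,\Omega)\le\overline{\mathcal A}(w,\Omega)$ whenever $w=u$ outside a compact subset of $V$. Then $u$ is real analytic in $V$ and solves the minimal surface system there.

In particular, if $V\Subset\Omega$ and $\overline{\mathcal A}(g,\Omega)<\infty$, then $\overline{\mathcal A}(\cdot,\Omega)$ has a minimizer among maps equal to $g$ outside $V$, and every minimizer is analytic in $V$.

Theorem 1 also gives explicit values. For a Lipschitz loop $\gamma$ in $\mathbb R^N$, let $P(\gamma)$ be the infimum of $\int_{\mathbb D}|\partial_1w\wedge\partial_2w|$ over its Lipschitz extensions $w$.

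**Theorem 3 (point singularities).** Let $n=2$. Let $u\in W^{1,1}(\Omega;\mathbb R^N)$ be locally Lipschitz outside $\{a_1,\dots,a_p\}$, with $\operatorname{rank}\nabla u\le1$ a.e. Let $P_i$ be the value of $P$ on the restriction of $u$ to a small circle about $a_i$. If there are disjoint discs $B(a_i,l_i)\subset\Omega$ with $l_i^2\ge P_i$, then
$$\overline{\mathcal A}(u,\Omega)=\int_\Omega\sqrt{1+|\nabla u|^2}\,dx+\sum_iP_i .$$

For circle-valued maps, $P_i=\pi|\deg(u,a_i)|$, so this confirms an expectation stated in [BSS]. The theorem also covers every map $\gamma(x/|x|)$ with $\gamma$ Lipschitz on a large disc, including the double eight.

**Theorem 4 (De Giorgi's envelope).** Let $n\ge2$, $N\ge1$ and $\overline{\mathcal A}(u,\Omega)<\infty$.

(a) We have $\lambda_u(\Omega)=\inf_C\overline{\mathcal A}(u,\Omega\setminus C)$, where $C$ ranges over finite unions of closed $(n-2)$-dimensional cubes. In particular, (1.1) holds for every planar map of finite relaxed area.

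(b) If $\min\{n,N\}\le2$, the same formula holds with $C$ ranging over all closed sets with $\mathcal H^{n-2}(C)<\infty$.

(c) If $\min\{n,N\}\ge3$, the formula in (b) fails for some $\Omega$ and some continuous $u\in W^{1,1}$ of finite relaxed area.

The counterexamples to subadditivity in [AD] are discontinuous. Continuity does not restore subadditivity.

**Theorem 5.** There is a homeomorphism $u$ of $\overline{\mathbb D}$, of class $W^{1,1}$ and of finite relaxed area, such that $\overline{\mathcal A}(u,\cdot)$ is not subadditive on open sets.

We do not obtain an analogue of Theorem 1 for $n\ge3$.

**Sources of the methods.** Replacing area by energy goes back to Douglas, Radó and Morrey. Monotone limits of conformal parametrizations are used in the uniformization of metric surfaces, for example in [NR]. Our upper bound rests on the approximation theorem of Iwaniec and Onninen [IO1]. Lemma 6 is modelled on the cylinder construction of [AD], the proof of Theorem 4(b) on the Federer–Fleming deformation, and Section 7 on Ponomarev's homeomorphisms.

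## 2. Preliminaries

We write $\|\cdot\|$ for the operator norm.

**(P1)** The functional $\overline{\mathcal A}(\cdot,U)$ is $L^1$-lower semicontinuous and bounds the total variation. It equals $\mathcal A$ on $C^1$ maps [AD]. The set function $\overline{\mathcal A}(u,\cdot)$ is increasing, and superadditive on disjoint open sets.

**(P2)** If $w\in L^1(U)\cap W^{1,p}_{\rm loc}(U)$ with $p=\min\{n,N\}$, then $\overline{\mathcal A}(w,U)\le\mathcal A(w,U)$. This follows by Meyers–Serrin approximation, since $\mathcal A$ is continuous on $W^{1,p}$.

**(P3)** Let $\Psi:U\to\mathbb R^n$ be locally Lipschitz and at most $m$-to-one. Suppose $\|(\nabla\Psi)^{-1}\|\le L$ a.e., where $L\ge1$. Then, for locally Lipschitz $w$ and integrable $f$,
$$\mathcal A(w\circ\Psi,U)\le mL^n\mathcal A(w,\Psi(U)),\qquad \int_U|f\circ\Psi|\le mL^n\int_{\Psi(U)}|f|.$$
Indeed, $\binom{I}{GT}=\operatorname{diag}(T^{-1},I)\binom IG T$ gives $|M(GT)|\le L^n|M(G)||\det T|$ when $\|T^{-1}\|\le L$. Now apply the area formula.

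**(P4)** We have $\overline{\mathcal A}(u,\Omega)=\sup_{\Omega'\Subset\Omega}\overline{\mathcal A}(u,\Omega')$.

To see this, take a smooth inward vector field $\xi$ transversal to the Lipschitz boundary. For small $t>0$, the diffeomorphism $\Phi_t=\mathrm{id}+t\xi$ maps $\overline\Omega$ into $\Omega$. By (P3),
$$\overline{\mathcal A}(u\circ\Phi_t,\Omega)\le(1+O(t))\,\overline{\mathcal A}(u,\Phi_t(\Omega)).$$
Since $u\circ\Phi_t\to u$ in $L^1$, lower semicontinuity gives the claim.

We use three published results on planar maps.

**(C1)** [IO1, Section 1, in particular Theorems 1.2, 1.3 and Remark 1.4.] A uniform limit of homeomorphisms $\overline{\mathbb D}\to\overline B$ is monotone. Under a monotone map, preimages of connected sets are connected. Every $\phi\in\mathcal M$ maps $\partial\mathbb D$ onto $\partial B$, and is the uniform and strong $W^{1,2}$ limit of smooth diffeomorphisms $\mathbb D\to B$.

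Consequently $\Sigma$ is a connected open subset of $\mathbb D$, the Jacobian $J\phi$ does not change sign, and
$$\int_{\mathbb D}f(\phi)\,|J\phi|\,dz=\int_Bf\,dx.\tag{2.1}$$
This holds for continuous $f$ by approximation, and hence for all Borel $f\ge0$. In particular, $u\circ\phi$ is well defined a.e. on $\Sigma\setminus Z$.

**(C2)** [IO1, Lemmas 2.8, 2.9, 3.1; IO2, Lemma 2.2 and §3.4.] Let $\phi\in\mathcal M$, let $Q\Subset B$ be an open disc, and put $U=\phi^{-1}(Q)$. The harmonic map in $\phi+W^{1,2}_0(U)$ is continuous on $\overline U$, equals $\phi$ on $\partial U$, and is a diffeomorphism of $U$ onto $Q$. This is a form of the Radó–Kneser–Choquet theorem.

**(C3)** [Mü] If $\phi_k\rightharpoonup\phi$ in $W^{1,2}(\mathbb D;\mathbb R^2)$ and $J\phi_k\ge0$, then $J\phi_k\rightharpoonup J\phi$ weakly in $L^1$ on compact subsets of $\mathbb D$.

## 3. Proof of Theorem 1

We always have $\operatorname{Area}(X)\le E(X)$. When $E(X)<\infty$, equality holds exactly when $X$ is weakly conformal.

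### Step 1. Every parametrization gives an upper bound

Let $X=(\phi,v)\in\mathcal P(u)$ have finite area. Fix a smooth domain $\Omega'\Subset\Omega$ and an open set $G$ with $\phi^{-1}(\overline{\Omega'})\subset G\Subset\Sigma$.

Take diffeomorphisms $\phi_j\to\phi$ as in (C1), and smooth maps $v_j\to v$ in $W^{1,2}(G)$ and a.e. By uniform convergence, $\phi_j^{-1}(\overline{\Omega'})\subset G$ for large $j$. Define
$$u_j=v_j\circ\phi_j^{-1}\quad\text{on }\Omega'.\tag{3.1}$$
The map $X_j=(\phi_j,v_j)$ parametrizes the graph of $u_j$ and converges strongly in $W^{1,2}(G)$. Therefore
$$\limsup_j\mathcal A(u_j,\Omega')\le\lim_j\int_G|\partial_1X_j\wedge\partial_2X_j|\le\operatorname{Area}(X).$$

Write $\vartheta(y)=\min\{1,|y|\}$. Let $f\in C(\overline B;\mathbb R^N)$. Since $J\phi_j\to J\phi$ in $L^1$, a change of variables and (2.1) give
$$\limsup_j\int_{\Omega'}\vartheta(u_j-f)\le\int_G\vartheta(v-f\circ\phi)|J\phi|\le\|u-f\|_{L^1(\Omega)}.$$
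As $f$ is arbitrary, $u_j\to u$ in measure on $\Omega'$. The gradients $\nabla u_j$ are bounded in $L^1(\Omega')$, so the Poincaré inequality and Rellich's theorem give convergence in $L^1(\Omega')$.

Thus $\overline{\mathcal A}(u,\Omega')\le\operatorname{Area}(X)$. By (P4),
$$\overline{\mathcal A}(u,\Omega)\le\operatorname{Area}(X).\tag{3.2}$$

### Step 2. Conformal coordinates for a recovery sequence

Suppose $\overline{\mathcal A}(u,\Omega)<\infty$. Let $u_k\in C^1(\Omega)$ be a recovery sequence, so that $u_k\to u$ in $L^1$ and $\mathcal A(u_k,\Omega)\to\overline{\mathcal A}(u,\Omega)$. Let $\Omega_k\Subset\Omega$ be open sets increasing to $\Omega$.

Give $B$ the measurable metric
$$g_k=I+\mathbf 1_{\Omega_k}\nabla u_k^{T}\nabla u_k .$$
For each $k$ it is bounded and uniformly elliptic. The measurable Riemann mapping theorem [AIM, Chapter 5] gives an orientation-preserving quasiconformal homeomorphism $\phi_k:\overline{\mathbb D}\to\overline B$ such that $\nabla\phi_k^Tg_k(\phi_k)\nabla\phi_k$ is a multiple of $I$ a.e. After composing with a Möbius map, $\phi_k$ sends three fixed points of $\partial\mathbb D$ to three fixed points $b_1,b_2,b_3$ of $\partial B$.

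On $\Sigma_k=\phi_k^{-1}(\Omega_k)$ put $v_k=u_k\circ\phi_k$. Conformality and $g_k\ge I$ give
$$\frac12\int_{\Sigma_k}\big(|\nabla\phi_k|^2+|\nabla v_k|^2\big)=\mathcal A(u_k,\Omega_k),\qquad \frac12\int_{\mathbb D}|\nabla\phi_k|^2\le|B|+\mathcal A(u_k,\Omega).\tag{3.3}$$

The maps $\phi_k$ are equicontinuous. Indeed, let $z_0\in\overline{\mathbb D}$ and let $\delta$ be small. The Courant–Lebesgue lemma gives $r\in(\delta,\sqrt\delta)$ such that $\phi_k(\overline{\mathbb D}\cap\partial B_r(z_0))$ is a Jordan curve or a crosscut of length at most $\varepsilon=c|\log\delta|^{-1/2}$. This curve divides $\overline B$ into two parts, one of diameter $O(\varepsilon)$. The image of $\overline{\mathbb D}\setminus\overline B_r(z_0)$ contains two of the $b_i$. Hence the small part is the image of $\overline{\mathbb D}\cap B_r(z_0)$.

Along a subsequence, $\phi_k\to\phi$ uniformly and weakly in $W^{1,2}$. By (C1), $\phi\in\mathcal M$.

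Every compact subset of $\Sigma=\phi^{-1}(\Omega)$ lies in $\Sigma_k$ for large $k$. Since $\Sigma$ is connected, (3.3) gives constants $c_k$ such that $v_k-c_k$ is bounded in $W^{1,2}_{\rm loc}(\Sigma)$. After passing to a further subsequence, one of the following holds:

1. $|v_k|\to\infty$ a.e. in $\Sigma$;
2. $v_k\to v$ a.e. and weakly in $W^{1,2}_{\rm loc}(\Sigma)$.

### Step 3. The limit parametrizes $u$

Let $f\in C(\overline B;\mathbb R^N)$. The functions $h_k=\vartheta(v_k-f\circ\phi_k)$ are bounded and converge a.e. in $\Sigma$. Their limit $h$ is $1$ in the first case and $\vartheta(v-f\circ\phi)$ in the second.

For compact $K\subset\Sigma$, (C3) and Egorov's theorem give
$$\int_Kh\,J\phi=\lim_k\int_Kh_k\,J\phi_k\le\lim_k\int_\Omega\vartheta(u_k-f)\le\|u-f\|_{L^1(\Omega)}.$$
In the first case, (2.1) would give $|\Omega|\le\|u-f\|_{L^1(\Omega)}$ for every $f$, which is false. So the second case holds, and
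$$\int_\Sigma\vartheta(v-u\circ\phi)\,J\phi\le2\|u-f\|_{L^1(\Omega)}.$$
Letting $f\to u$ shows that $X=(\phi,v)\in\mathcal P(u)$.

By (3.3) and weak lower semicontinuity on compact subsets of $\Sigma$, we have $E(X)\le\overline{\mathcal A}(u,\Omega)$. Together with (3.2), this proves the two equalities, attainment and conformality. If $\overline{\mathcal A}(u,\Omega)=\infty$, the equalities follow from (3.2) alone.

### Step 4. Splitting the area

Suppose $u$ has finite relaxed area, so that $u\in BV$. There are $C^1$ maps $f_i$ such that the sets $S_i=\{u=f_i,\ \nabla u=\nabla f_i\}$ cover almost all of $\Omega$.

Let $X\in\mathcal P(u)$. By (2.1), the sets $\phi^{-1}(S_i)\setminus Z$ cover almost all of $\Sigma\setminus Z$. On each of them, the Sobolev maps $v$ and $f_i\circ\phi$ agree a.e., and so do their gradients. Hence
$$\nabla v=(\nabla u\circ\phi)\nabla\phi\quad\text{a.e. on }\Sigma\setminus Z.\tag{3.4}$$
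By (2.1), the area of $X$ on $\Sigma\setminus Z$ equals $\mathcal A(u,\Omega)$. This proves (1.2). ∎

## 4. Proof of Theorem 2

Take a weakly conformal $X=(\phi,v)\in\mathcal P(u)$ with $E(X)=\overline{\mathcal A}(u,\Omega)$. Let $Q\Subset V$ be a disc, and put $U=\phi^{-1}(Q)\Subset\Sigma$. Let $\tilde X=(\tilde\phi,\tilde v)$ equal $X$ outside $U$, and equal the harmonic map in $X+W^{1,2}_0(U)$ inside $U$.

By (C2), $\tilde\phi$ is continuous and its fibres over $Q$ are single points. Its other fibres are those of $\phi$. Thus $\tilde\phi\in\mathcal M$.

Define $\tilde u=\tilde v\circ\tilde\phi^{-1}$ in $Q$, and $\tilde u=u$ elsewhere. In $Q$, the map $\tilde u$ is analytic and its graph has finite area. So $\tilde u\in W^{1,1}(Q)$, and $\tilde u\in L^1(\Omega)$. Since $\nabla\tilde\phi=\nabla\phi$ a.e. outside $U$, we have $\tilde X\in\mathcal P(\tilde u)$.

Minimality of $u$, Theorem 1 and Dirichlet's principle give
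$$E(X)=\overline{\mathcal A}(u,\Omega)\le\overline{\mathcal A}(\tilde u,\Omega)\le E(\tilde X)\le E(X).$$
Equality in Dirichlet's principle forces $X=\tilde X$, so $u=\tilde u$ a.e. in $Q$. The graph of $u$ over $Q$ is parametrized by a conformal harmonic immersion, and is therefore minimal.

For the last assertion, a minimizing sequence has bounded variation and is fixed on a set of positive measure. Compactness in $BV$ and (P1) give a minimizer. ∎

## 5. Proof of Theorem 3

If two loops are joined by a Lipschitz homotopy of area $a$, their values of $P$ differ by at most $a$. Since $\operatorname{rank}\nabla u\le1$, it follows that $P(u|_{\partial B(a_i,r)})=P_i$ for all $0<r<l_i$. We work at one singularity, placed at $0$, and drop the index $i$.

**Upper bound.** Since $u\in W^{1,1}$, there are radii $r\to0$ with $r\int_{\partial B_r}(|u|+|\nabla u|)\to0$. Let $w$ be a Lipschitz extension of $u(r\,\cdot)|_{\mathbb S^1}$ with area at most $P+r$. Replace $u$ by $u(rx/|x|)$ on $B_r\setminus B_\eta$, and by $w(x/\eta)$ on $B_\eta$. The new graph over $B_r$ has area at most
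$$\pi r^2+r\int_{\partial B_r}|\nabla u|+\eta\int_{\mathbb D}|\nabla w|+P+r.$$
Do this at each singularity, and let $\eta\to0$ and then $r\to0$. The maps converge to $u$ in $L^1$, so (P1) and (P2) give the upper bound.

**Lower bound.** Let $X$ attain the minimum in (1.2). Let $\sigma$ be the image under $\phi$ of the measure $\mathbf 1_Z|\partial_1X\wedge\partial_2X|\,dz$. It suffices to prove $\sigma(B_l)\ge P$.

Fix $l'<l$ and take the maps $u_j$ of (3.1), with $\overline B_{l'}\subset\Omega'$. We claim that, for compact $K\subset\Omega'$,
$$\limsup_j\int_K|\nabla u_j-\nabla u|\le\sigma(K),\qquad\limsup_j\int_K|\partial_1u_j\wedge\partial_2u_j|\le\sigma(K).\tag{5.1}$$

Let $0\le\zeta\in C_c(\Omega')$, and let $F$ be a continuous matrix field. A change of variables and strong convergence give
$$\lim_j\int\zeta|\nabla u_j-F|=\int_\Sigma\zeta(\phi)\,\big|\nabla v\operatorname{adj}\nabla\phi-F(\phi)J\phi\big|\le\int\zeta\,d\sigma+\int\zeta|\nabla u-F|.$$
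On $Z$ we used that the entries of $\nabla v\operatorname{adj}\nabla\phi$ are, up to sign, components of $\partial_1X\wedge\partial_2X$. Off $Z$ we used (3.4). Letting $F\to\nabla u$ in $L^1$ and $\zeta\downarrow\mathbf 1_K$ proves the first inequality.

Similarly, $\int\zeta|\partial_1u_j\wedge\partial_2u_j|$ converges to $\int_\Sigma\zeta(\phi)|\partial_1v\wedge\partial_2v|$. The last integrand vanishes off $Z$, by (3.4) and the rank assumption. This proves (5.1).

Put
$$e_j=u_j-u,\qquad m(r)=\sigma(\overline B_r),\qquad \ell_j(r)=\int_{\partial B_r}|\nabla e_j|.$$
Along a subsequence, $e_j\to0$ in $L^1(\partial B_r)$ for a.e. $r<l'$. Fatou's lemma and (5.1) on annuli give $\liminf_j\ell_j(r)\le m'(r)$ for a.e. $r<l'$.

Fix such an $r$. On $\partial B_r$ we have $\max|e_j|\le\min|e_j|+\ell_j(r)/2$, and $\min|e_j|\to0$. The homotopy $u+te_j$, $0\le t\le1$, on this circle has area at most
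$$\int_{\partial B_r}|e_j|\Big(|\nabla u|+\frac12|\nabla e_j|\Big).$$
The lower limit of this quantity is at most $m'(r)^2/4$. Filling $u_j|_{\partial B_r}$ by $u_j|_{B_r}$ and using (5.1), we obtain
$$P\le m(r)+\tfrac14m'(r)^2 .$$
Since $l'$ was arbitrary, this holds for a.e. $r<l$.

If $m(r)\ge P$ for some $r<l$, we are done. Otherwise $\sqrt{P-m}$ is positive and nonincreasing, with derivative at most $-1$ a.e. Hence $\sqrt{P-m(r)}\le\sqrt P-r$ for $r<l$. Since $l\ge\sqrt P$, this gives $\sigma(B_l)\ge P$. ∎

## 6. Proof of Theorem 4(a) and (b)

Write $\lambda=\lambda_u$. It is a finite outer measure. By (P1), it is additive on sets at positive distance. Hence it is a finite Borel measure, and is inner regular on Borel sets.

Fix a recovery sequence $u_k$ in $\Omega$ such that $|M(\nabla u_k)|\,dx$ converges weakly* on $\overline\Omega$ to a measure $\mu$. We have $\overline{\mathcal A}(u,\Omega')\le\mu(\overline{\Omega'})$ for $\Omega'\Subset\Omega$, and $\mu(\overline\Omega)=\overline{\mathcal A}(u,\Omega)$. So (P4) gives $\mu(\partial\Omega)=0$.

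**Lemma 6.** If $S\subset\Omega$ is a $C^1$ submanifold of dimension $n-2$, then $\lambda(S)=0$.

*Proof.* The assertion is local and, by (P3), invariant under $C^1$ changes of coordinates. So we may assume $S=\{0\}\times G\subset\mathbb C\times\mathbb R^{n-2}$, where $G$ is an open cube and $V_\rho=B_\rho\times G\Subset\Omega$ for small $\rho$.

Let $0<\eta<\min\{1,\rho/2\}$. Put $h(\theta)=\theta$ for $|\theta|\le\pi-\eta$ and $h(\pm\pi)=0$, and interpolate affinely. Define
$$\Psi_1(re^{i\theta})=re^{ih(\theta)/2},\qquad\Psi_2(z)=z+(\eta-|z|/2)_+,\qquad\Psi_3(re^{i\theta})=re^{2i\theta}.$$
These maps have the following properties:

* $\Psi_1$ is at most two-to-one, and sends $B_\rho$ into $\{0\}\cup\{z\in B_\rho:\operatorname{Re}z>0\}$.
* $\Psi_2$ sends that set injectively into $\{z\in B_\rho:\operatorname{Re}z>0,\ |z|\ge\eta/2\}$.
* $\Psi_3$ is injective on the open right half-plane.

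The inverses of their differentials have norms at most $2$, $2$ and $1$.

Thus $\Psi=(\Psi_3\circ\Psi_2\circ\Psi_1)\times\mathrm{id}$ maps $V_\rho$ into $V_\rho\setminus V_{\eta/2}$, and satisfies (P3) with $m=2$ and $L=4$. Using the sequence $u_k\circ\Psi$, we get
$$\overline{\mathcal A}(u\circ\Psi,V_\rho)\le2\cdot4^n\,\mu\big((\overline B_\rho\setminus\{0\})\times\overline G\big).$$

The map $\Psi$ is the identity outside a set whose measure tends to $0$ with $\eta$. Composition with $\Psi$ is bounded on $L^1$, uniformly in $\eta$. Approximating $u$ by bounded maps, we see that $u\circ\Psi\to u$ in $L^1$. The same bound therefore holds for $\overline{\mathcal A}(u,V_\rho)$, and it tends to $0$ with $\rho$. ∎

The next lemma closes jumps cheaply once a set of codimension two has been removed.

**Lemma 7.** Let $Q_1,\dots,Q_p$ be distinct relatively open $(n-1)$-faces of a cubical grid of side $\delta$. Put $\Gamma=\bigcup\overline{Q_i}$, and let $C$ be the union of their relative boundaries. Let $U$ be a bounded open set containing each $Q_i$ and its two adjacent open cubes. Suppose $w\in L^1(U)$ is locally Lipschitz in $U\setminus\Gamma$, and Lipschitz on each of those cubes, with traces $w^\pm$. Then
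$$\overline{\mathcal A}(w,U\setminus C)\le\mathcal A(w,U\setminus\Gamma)+\int_\Gamma|w^+-w^-|+c_n\delta\big(\mathcal A(w^+,\Gamma)+\mathcal A(w^-,\Gamma)\big).$$
The last two terms are $(n-1)$-dimensional graph areas.

*Proof.* Fix a face $Q$, with coordinates $(y,s)\in Q\times\mathbb R$. Let $f=w^-$ and $g=w^+$. For $c\in Q$, let $H:Q\times[0,1]\to\mathbb R^N$ be the concatenation of three homotopies:

1. from $f$ to the constant $f(c)$, through the maps $f(c+t(y-c))$;
2. from $f(c)$ to $g(c)$, along a segment;
3. from $g(c)$ to $g$, through the maps $g(c+t(y-c))$.

Let $a(c)$ be the $n$-dimensional area of the map $(y,t)\mapsto(y,H(y,t))$.

For the first piece, take an orthonormal basis with $e_1$ parallel to $y-c$. The wedge of the partial derivatives is, up to sign,
$$|y-c|\,(0,\partial_1f)\wedge(e_1,0)\wedge\bigwedge_{i\ge2}(e_i,t\,\partial_if).$$
Its components are $|y-c|$ times distinct minors of $\nabla f$, multiplied by powers of $t$. Its norm is therefore at most $\sqrt n\,\delta\,|M(\nabla f)|(c+t(y-c))$.

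Integrate in $y$ and average over $c\in Q$. Change variables in $y$ when $t\ge\frac12$, and in $c$ when $t<\frac12$. The result is at most $2^{n-1}\sqrt n\,\delta\,\mathcal A(f,Q)$. The third piece is treated in the same way, and the second has area $|Q|\,|f(c)-g(c)|$. So we can choose $c$ with
$$a(c)\le\int_Q|f-g|+c_n\delta\big(\mathcal A(f,Q)+\mathcal A(g,Q)\big).$$

Let $d(y)=\operatorname{dist}(y,\partial Q)$. On the pyramid $\{0<s<d(y)/2\}$, replace $w$ by
$$w_\eta(y,s)=\begin{cases}H\big(y,\ s/(\eta d(y))\big),&s\le\eta d(y),\\[2pt] w\big(y,\ (s-\eta d(y))/(1-2\eta)\big),&s>\eta d(y).\end{cases}$$
The pyramids of different faces are disjoint. The resulting map is locally Lipschitz in $U\setminus C$, and tends to $w$ in $L^1$ as $\eta\to0$.

The first part of the new graph is parametrized by $(y,\eta td(y),H(y,t))$, so its area tends to $a(c)$. By (P3), the area of the second part is at most $1+O(\eta)$ times the area of the graph of $w$ over the pyramid. Now apply (P1) and (P2). ∎

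### Proof of (a)

By Lemma 6, $\lambda(\Omega)=\lambda(\Omega\setminus C)\le\overline{\mathcal A}(u,\Omega\setminus C)$ for every admissible $C$.

For the converse, take an open cover $(A_i)_{i\ge1}$ of $\Omega$ with $\sum_i\overline{\mathcal A}(u,A_i)<\lambda(\Omega)+\varepsilon$. Choose an open set $\Omega'\Subset\Omega$ with $\mu(\overline\Omega\setminus\Omega')<\varepsilon$. By compactness, there are $s>0$ and open sets $A_i'\Subset A_i$, $1\le i\le p$, such that every closed cube of side $s$ meeting $\overline{\Omega'}$ lies in some $A_i'$.

Let $u_k^i$ be recovery sequences in $A_i$. Put $u^0_k=u_k$ and $A_0'=\bigcup_{i=1}^pA_i'$. We may assume $\|u^i_k-u\|_{L^1(A_i')}\le1/k$ for $0\le i\le p$. Then the functions
$$G_k=\sum_{i=0}^p\mathbf 1_{A_i'}\big(|M(\nabla u_k^i)|+k|u_k^i-u|\big)$$
are bounded in $L^1$. By Fubini's theorem and Fatou's lemma, there is a grid of side $s$ on whose $(n-1)$-skeleton the integrals of $G_k$ are bounded along a subsequence.

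To each cube of this grid meeting $\overline{\Omega'}$, assign an index $i\ge1$ such that the cube lies in $A_i'$. Set $w_k=u_k^i$ on that cube, and $w_k=u_k$ on the rest of $\Omega$. Let $\Gamma$ be the union of the boundaries of these cubes. Then $w_k\to u$ in $L^1$, and
$$\limsup_k\mathcal A(w_k,\Omega\setminus\Gamma)\le\lambda(\Omega)+2\varepsilon,\qquad\int_\Gamma|w_k^+-w_k^-|\to0,\qquad\sup_k\mathcal A(w^\pm_k,\Gamma)<\infty.$$

Subdivide the grid to a small side $\delta$. Lemma 7 applies with a set $C_\delta$ that does not depend on $k$. Lower semicontinuity gives
$$\overline{\mathcal A}(u,\Omega\setminus C_\delta)\le\lambda(\Omega)+2\varepsilon+O(\delta).$$
Let $\delta\to0$ and then $\varepsilon\to0$. ∎

### Proof of (b)

The case $n=2$ is (a), so let $n\ge3$ and $N\le2$. By (a), it suffices to prove $\lambda(C\cap\Omega)=0$ for closed $C$ with $\mathcal H^{n-2}(C)<\infty$.

Such a set is the union of a purely $(n-2)$-unrectifiable Borel set and a set covered by countably many $C^1$ submanifolds of dimension $n-2$. By Lemma 6 and inner regularity, it suffices to treat a compact purely unrectifiable set $K\subset C\cap\Omega$. By the Besicovitch–Federer theorem [Ma, Theorem 18.1], after a rotation the projections of $K$ on all coordinate $(n-2)$-planes are null.

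Fix an open set $V$ with $K\subset V\Subset\Omega$. Let $\delta$ be so small that $K_\delta=\{\operatorname{dist}(\cdot,K)\le\sqrt n\,\delta\}$ lies in $V$. Consider the grids $a+\delta\mathbb Z^n$, with $a\in[0,\delta)^n$. Call a closed face, of any dimension up to $n$, *bad* if it meets $K$, and *good* otherwise.

For a.e. $a$, all 2-faces are good. So there is $\eta>0$ such that, for a set of $a$ of measure at least $\delta^n/2$, all 2-faces are good and all good faces have distance at least $\eta$ from $K$. Put
$$G_k=\big(|M(\nabla u_k)|+|u_k|\big)\mathbf 1_{\{\eta\le\operatorname{dist}(\cdot,K)\le\sqrt n\delta\}}.$$
By Fubini's theorem, for each $k$ one of these grids satisfies
$$\sum_{j=2}^{n-1}\delta^{n-j}\int_{j\text{-skeleton}}G_k\,d\mathcal H^j\le c\int G_k\,dx.$$

Let $T_k\subset K_\delta$ be the union of its bad $n$-cubes. Put $w_k=u_k$ on the good faces. On the bad faces $F$ of dimension $j=3,\dots,n$, successively, extend $w_k$ from $\partial F$ so that it is $0$-homogeneous about the centre of $F$.

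Since $N\le2$, only minors of order at most two occur. Also $|x|^{-2}$ is locally integrable in dimension $j\ge3$. Hence, with tangential gradients,
$$\int_F\big(|M(\nabla w_k)|+|w_k|\big)\le c\delta\int_{\partial F}\big(|M(\nabla w_k)|+|w_k|\big),\qquad\int_F|\nabla w_k|^2\le c\delta\int_{\partial F}|\nabla w_k|^2.$$

The map $w_k$ is bounded in $V$, and locally Lipschitz outside a polyhedron of dimension at most $n-3$. The second estimate therefore gives $w_k\in W^{1,2}(V)$, so (P2) applies. Iterating the first estimate gives
$$\limsup_k\int_{T_k}\big(|M(\nabla w_k)|+|w_k|\big)\le c\,\varepsilon_\delta,\qquad\varepsilon_\delta=\mu(K_\delta\setminus K)+\int_{K_\delta}|u|.$$

Outside $T_k$ we have $w_k=u_k$ and $\operatorname{dist}(\cdot,K)\ge\eta$. Thus
$$\limsup_k\overline{\mathcal A}(w_k,V)\le\mu(\overline V\setminus K)+c\,\varepsilon_\delta,\qquad\limsup_k\|w_k-u\|_{L^1(V)}\le c\,\varepsilon_\delta .$$
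As $\delta\to0$ we have $\varepsilon_\delta\to0$. So $\lambda(K)\le\overline{\mathcal A}(u,V)\le\mu(\overline V\setminus K)$. Shrinking $V$ to $K$ gives $\lambda(K)=0$. ∎

## 7. The two counterexamples

### A common construction

Fix $d\in\{2,3\}$. Let $\mathbb B$ be the open unit ball of $\mathbb R^d$, let $K_0=\overline{\mathbb B}$, and put $\tau_j=2^{-j-2}$.

Suppose $K_j$ is a finite disjoint union of closed balls, and let $0<\delta_j\le2^{-j}$. Choose finitely many disjoint closed balls in its interior, of diameter at most $\delta_j$ and total volume at least $(1-\tau_j)|K_j|$. Shrink each about its centre by the factor $1-\tau_j$, and call the union $K_{j+1}$. Then $K=\bigcap_jK_j$ has positive measure.

We use two smooth diffeomorphisms at each step.

* The map $h_j$ is the identity outside the chosen balls and is radial in each. It contracts each ball of $K_{j+1}$ about its centre by a factor $a_j\le\frac12$. We can arrange $\|\nabla h_j\|\le2/\tau_j$, however small $a_j$ is.
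* The map $g_j$ is the identity outside a compact subset of the interior of $K_j$. It is a translation near the centre of each ball of $K_{j+1}$. We specify it in each example.

Take $a_j$ so small that $g_j$ is a translation on each ball of $h_j(K_{j+1})$, and that $a_j\|\nabla g_{j+1}\|_\infty\le\tau_{j+1}$. Define
$$\psi_0=\mathrm{id},\qquad\psi_{j+1}=\psi_j\circ g_j\circ h_j,\qquad f_j=\psi_j^{-1},\qquad C_j=\psi_j(K_j).$$

On $K_j$ we have $\nabla\psi_j=a_0\cdots a_{j-1}I$. It follows that, for $k\ge j\ge1$:

* $\psi_k=\psi_j$ outside $K_j$;
* $\psi_k(D)=\psi_j(D)$ for each ball $D$ of $K_j$;
* $\|\nabla\psi_k\|\le2^{2-j}$ on $K_j$.

Thus the $\psi_j$ are uniformly Lipschitz, and $\psi_j$ and $f_j$ converge uniformly to mutually inverse homeomorphisms of $\overline{\mathbb B}$. Let $f=\lim f_j$. It equals $f_j$ outside $C_j$, so it is smooth outside the compact null set $C_\infty=\bigcap_j C_j\subset\mathbb B$.

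The integrals $\int_{C_j}|\nabla f_k|=\int_{K_j}|\operatorname{adj}\nabla\psi_k|$ tend to $0$ as $j\to\infty$, uniformly in $k\ge j$. Hence $f\in W^{1,1}$. The areas $\mathcal A(f_j,\mathbb B)=\mathcal A(\psi_j,\mathbb B)$ are bounded, so $\mathcal A(f,\mathbb B)$ and $\overline{\mathcal A}(f,\mathbb B)$ are finite. Finally,
$$\int_{C_j}\det\nabla f_k=|K_j|\ge|K|\qquad(k\ge j).\tag{7.1}$$

### Proof of Theorem 4(c)

Take $d=3$ and $g_j=\mathrm{id}$. All $h_i$ with $i\ge j$ preserve the balls chosen at step $j$ and fix their complement. Hence $|f-f_j|\le\delta_j$.

On $\Omega=\mathbb B\times(0,1)^{n-3}$, put $u_j(x',x'')=(f_j(x'),0)\in\mathbb R^N$ and $u=\lim u_j$. Then $u$ is continuous, belongs to $W^{1,1}$, and has finite relaxed area.

Choose $a_j$ so small that the diameters of the balls of $C_{j+1}$ sum to at most $2^{-j}$. Then $C=C_\infty\times[0,1]^{n-3}$ is closed, and $\mathcal H^{n-2}(C)=0$.

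Let $O_1,O_2,\dots$ list the finite unions of rational open boxes compactly contained in $\Omega$. The number $\delta_j$ is chosen after $u_j$ is known. By (P1), we can take it so small that $\|w-u_j\|_\infty\le\delta_j$ implies
$$\overline{\mathcal A}(w,O_i)\ge\mathcal A(u_j,O_i)-2^{-j}\qquad(1\le i\le j).$$
This applies to $w=u$ for every $j$.

Let $\nu$ be a weak* limit in $\Omega$ of a subsequence of $|M(\nabla u_j)|\,dx$. Then $\overline{\mathcal A}(u,O_i)\ge\nu(O_i)$ for all $i$. By exhaustion, $\overline{\mathcal A}(u,A)\ge\nu(A)$ for all open $A\subset\Omega$. Hence $\lambda_u(\Omega)\ge\nu(\Omega)$.

Outside $C$, the map $u$ is smooth and $\nu=|M(\nabla u)|\,dx$. By (7.1), $\nu(C\cap\Omega)\ge|K|$. Therefore
$$\lambda_u(\Omega)\ge\overline{\mathcal A}(u,\Omega\setminus C)+|K|>\overline{\mathcal A}(u,\Omega\setminus C).\qquad∎$$

### Proof of Theorem 5

Take $d=2$ and $\delta_j=2^{-j}$, and fix all the sets $K_j$ first. Next choose $g_j$ to move the centre of each disc of $K_{j+1}$ onto the horizontal diameter of the disc of $K_j$ containing it. This is done by moving the centres one at a time with compactly supported flows. Then choose the $a_j$.

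By induction, all discs of $C_j$ are centred on the horizontal axis. So $C_\infty\subset(-b,b)\times\{0\}$ for some $b<1$. Put $u=f$. We prove
$$\lambda_u(\mathbb D)\le\mathcal A(u,\mathbb D)<\overline{\mathcal A}(u,\mathbb D).\tag{7.2}$$

*The first inequality.* Let $R=(-b,b)\times(-\rho,\rho)\Subset\mathbb D$ and $0<\eta<\rho/2$. Let $q$ be the odd function with $q(s)=s$ on $[\eta,\rho]$ that is affine on $(0,\eta]$ and has $q(0+)=\rho$. Put $w_\eta(x)=u(x_1,q(x_2))$.

This map is Lipschitz on each half of $R$, with traces $u(\cdot,\pm\rho)$ on the axis. It tends to $u$ in $L^1(R)$ as $\eta\to0$. By (P3), its graph area off the axis is at most $2\mathcal A(u,R)$.

Apply Lemma 7 with a subdivision of $(-b,b)$ of mesh $\delta<\rho$, and let $\eta\to0$. Finite sets are $\lambda_u$-null by Lemma 6, so
$$\lambda_u(C_\infty)\le2\mathcal A(u,R)+\int_{-b}^b|u(t,\rho)-u(t,-\rho)|\,dt+c(\rho)\,\delta .$$
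Let $\delta\to0$ and then $\rho\to0$. Since $u$ is continuous, $\lambda_u(C_\infty)=0$. As $u$ is smooth elsewhere, the first inequality in (7.2) follows.

*The second inequality.* Suppose it fails. By (1.2), an energy-minimizing $X=(\phi,v)\in\mathcal P(u)$ has $\partial_1X\wedge\partial_2X=0$ a.e. on $Z$. We may assume $v$ is bounded, since projecting $v$ onto $\overline{\mathbb D}$ keeps $X$ in $\mathcal P(u)$ and does not increase the energy.

Choose $\zeta\in C_c^\infty(\mathbb D)$ equal to $1$ near $C_\infty$. The function $\zeta(\phi)v^1$ belongs to $W^{1,2}$ and has compact support in $\Sigma$. Hence
$$\int_\Sigma\det\nabla\big(\zeta(\phi)v^1,v^2\big)=0.$$
The integrand vanishes a.e. on $Z$. By (3.4), (2.1) and the constant sign of $J\phi$, we obtain
$$I:=\int_{\mathbb D}\det\nabla(\zeta u^1,u^2)=0.$$

On the other hand, for large $j$, (7.1) gives
$$0=\int_{\mathbb D}\det\nabla(\zeta f_j^1,f_j^2)=\int_{\mathbb D\setminus C_j}\det\nabla(\zeta u^1,u^2)+|K_j|.$$
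Letting $j\to\infty$ gives $I=-|K|<0$, a contradiction. This proves (7.2).

If $\overline{\mathcal A}(u,\cdot)$ were subadditive, compactness would give $\overline{\mathcal A}(u,\Omega')\le\lambda_u(\mathbb D)$ for all open $\Omega'\Subset\mathbb D$. By (P4), this contradicts (7.2). ∎

## References

[AD] E. Acerbi, G. Dal Maso, *New lower semicontinuity results for polyconvex integrals*, Calc. Var. PDE 2 (1994), 329–371.

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[BEPS] G. Bellettini, A. Elshorbagy, M. Paolini, R. Scala, *On the relaxed area of the graph of discontinuous maps from the plane to the plane taking three values with no symmetry assumptions*, arXiv:1901.01781.

[BES1] G. Bellettini, A. Elshorbagy, R. Scala, *The $L^1$-relaxed area of the graph of the vortex map: optimal upper bound*, arXiv:2409.18143.

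[BES2] G. Bellettini, A. Elshorbagy, R. Scala, *The $L^1$-relaxed area of the graph of the vortex map: optimal lower bound*, Nonlinear Anal. 256 (2025), 113803.

[BP] G. Bellettini, M. Paolini, *On the area of the graph of a singular map from the plane to the plane taking three values*, Adv. Calc. Var. 3 (2010), 371–386.

[BSS] G. Bellettini, R. Scala, G. Scianna, *Upper bounds for the relaxed area of $\mathbb S^1$-valued Sobolev maps and its countably subadditive interior envelope*, Rev. Mat. Iberoam. 40 (2024), 2135–2178.

[DG] E. De Giorgi, *On the relaxation of functionals defined on cartesian manifolds*, in Developments in Partial Differential Equations and Applications to Mathematical Physics, Plenum, 1992.

[IO1] T. Iwaniec, J. Onninen, *Monotone Sobolev mappings of planar domains and surfaces*, Arch. Ration. Mech. Anal. 219 (2016). Numbering as in arXiv:1505.06439.

[IO2] T. Iwaniec, J. Onninen, *Monotone Hopf-harmonics*, Arch. Ration. Mech. Anal. 237 (2020). Numbering as in arXiv:1812.02811.

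[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[MS] D. Mucci, R. Scala, *Explicit formulas of strict BV relaxed energies for polyconvex functionals with linear growth*, arXiv:2608.03821.

[Mü] S. Müller, *Higher integrability of determinants and weak convergence in $L^1$*, J. Reine Angew. Math. 412 (1990), 20–34.

[NR] D. Ntalampekos, M. Romney, *Polyhedral approximation of metric surfaces and applications to uniformization*, Duke Math. J. 172 (2023).

[S1] R. Scala, *Optimal estimates for the triple junction function and other surprising aspects of the area functional*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).

[S2] R. Scala, *On the relaxation of polyconvex functionals with linear growth under strict convergence in BV*, arXiv:2508.11041.
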